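\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Linear Sobolev extension in planar spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a metric measure space homeomorphic to a subset of the plane, Sobolev functions with exponent $1<p<\infty$ and functions of bounded variation extend from an arbitrary subset by a linear operator whose norm is bounded by an absolute constant. No doubling condition or Poincar\'e inequality is assumed. For open sets $\Omega\subset D\subset\rr^2$ and $1\le p<\infty$, we deduce that if all $W^{1,p}$-functions extend from $\Omega$ to $D$, then they extend linearly. In $\rr^n$, $n\ge3$, this statement is false for every $p\ne2$.
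\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a metric measure space we mean a locally complete and separable metric space $X$ with a Borel measure $\mu$ that is positive and finite on balls. For $1\le p<\infty$, the Sobolev space $N^{1,p}(X)$ carries the norm
\[
\|u\|_{N^{1,p}(X)}=\Big(\int_X |u|^p+g_u^p\,d\mu\Big)^{1/p},
\]
where $g_u$ is the minimal $p$-weak upper gradient of $u$. On an open subset of $\rr^n$ with the Lebesgue measure this is the usual space $W^{1,p}$, and $g_u=|\nabla u|$.

For $S\subset X$, the trace space $N^{1,p}(X)|_S$ consists of the restrictions $f=u|_S$, and the norm of $f$ is the infimum of the norms of its extensions $u$. Identities and inequalities ``on $S$'' are understood to hold outside a negligible set. One may take the negligible sets to be those of zero $p$-capacity or those of zero measure; our results hold under both conventions. The space $BV(X)|_S$ is defined in the same way, with sets of zero measure. Near-optimal extensions exist by definition, but they need not depend linearly on $f$. The question is when they can be chosen to do so.

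In $\rr^n$, linear extension operators are known for all $W^{1,p}$-extension domains when $p>1$ \cite{HKT1}, for all closed sets when $p>n$ \cite{Shv,FIL}, and for suitably thick closed sets when $p\le n$ \cite{TV}. In metric spaces they are known for sets satisfying a measure density condition, provided that $\mu$ is doubling and supports a Poincar\'e inequality \cite{HKT2,GIZ}. The maximal function estimates behind these results are not available for $p=1$ or for a general measure.

Two recent results suggest that topology can replace these estimates. Koskela, Rajala and Zhang \cite{KRZ} characterized the bounded simply connected planar $W^{1,1}$-extension domains and constructed a linear extension operator for each of them. For $1<p<\infty$, linear extension from the leaves of a finite tree with arbitrary weights was obtained in \cite{JL,PSE}, with bounds depending only on $p$; the radially symmetric binary case is due to Fefferman and Klartag \cite{FK}. Our main result shows that planarity alone suffices.

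\begin{thm}\label{thm:main}
Let $X$ be a metric measure space homeomorphic to a subset of the plane, let $S\subset X$, and let $1<p<\infty$. Then there is a linear operator $E\colon N^{1,p}(X)|_S\to N^{1,p}(X)$ such that $Ef=f$ on $S$ and
\[
\|Ef\|_{N^{1,p}(X)}\le C\|f\|_{N^{1,p}(X)|_S},
\]
where $C$ is an absolute constant. If $b\ge0$ and $f\le b$ on $S$, then $Ef\le b$ on $X$. The same holds with $BV$ in place of $N^{1,p}$.

If $X$ is homeomorphic to a subset of a closed surface $M$, then these statements hold with $C=C(M)$.
\end{thm}

The constant does not depend on $p$, the metric, the measure or the set. The theorem applies, for instance, to planar domains with degenerate weights, to metric surfaces and to Sierpi\'nski carpets. It cannot hold for $N^{1,1}$: by Peetre's theorem \cite{Pee}, it fails when $S$ is a line in $\rr^2$.

A \emph{network} is a finite graph with weights $c_e>0$ on its edges. The energy of a function $h$ on its vertices is $\ce(h)=\sum_{e=vw}c_e|h(v)-h(w)|^p$. The results for trees extend as follows.

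\begin{cor}\label{cor:networks}
Let $S$ be a set of vertices of a connected planar network, and let $1<p<\infty$. There is a linear operator $E$ extending functions from $S$ to all vertices such that $\ce(Ef)\le C^p\ce(h)$ for every extension $h$ of $f$. Here $C$ is an absolute constant.
\end{cor}

For planar open sets we also obtain the space $W^{1,1}$.

\begin{thm}\label{thm:domains}
Let $\Omega\subset D\subset\rr^2$ be open, and let $1\le p<\infty$. Suppose that each $u\in W^{1,p}(\Omega)$ has an extension in $W^{1,p}(D)$ of norm at most $\Lambda\|u\|_{W^{1,p}(\Omega)}$. Then there is a linear extension operator $W^{1,p}(\Omega)\to W^{1,p}(D)$ of norm at most $C\Lambda$, where $C$ is an absolute constant. The same holds for $BV$.
\end{thm}

Taking $D=\rr^2$ and $p=1$, we see that every planar $W^{1,1}$-extension domain has a linear extension operator. This removes boundedness and simple connectivity from \cite[Corollary 1.2]{KRZ}.

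Planarity cannot be dropped, even for the Lebesgue measure and even if every Sobolev function on the subset has an extension.

\begin{thm}\label{thm:counter}
Let $n\ge3$ and $1\le p<\infty$, $p\ne2$. There are bounded domains $\Omega\subset D\subset\rr^n$ such that the restriction map $W^{1,p}(D)\to W^{1,p}(\Omega)$ is onto but has no bounded linear right inverse. For $p=1$ the same domains have this property for $BV$.
\end{thm}

For $p=2$ the extension of least norm is linear. By the open mapping theorem we therefore have the following dichotomy.

\begin{cor}
Let $n\ge2$ and $1\le p<\infty$. The following are equivalent:
\begin{enumerate}
\item Whenever $\Omega\subset D$ are domains in $\rr^n$ and every function in $W^{1,p}(\Omega)$ extends to a function in $W^{1,p}(D)$, there is a bounded linear extension operator.
\item $n=2$ or $p=2$.
\end{enumerate}
\end{cor}

The domain $D$ in Theorem~\ref{thm:counter} is irregular. We make no claim about the case $D=\rr^n$, $n\ge3$, $p=1$.

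We now describe the proofs and the origin of their ingredients. Given finitely many Sobolev functions, we regard them as one map $U$ into $\ell_p^N$ and build a Whitney decomposition adapted to $U$ instead of the metric of $X$. Planarity keeps its overlap bounded. This allows us to push $U$ into any convex set at a bounded cost in energy (Section~\ref{sec:retraction}). The covering lemma behind this is a variant of the arguments of Klein, Plotkin and Rao \cite{KPR} and Fujiwara and Papasoglu \cite{FP}; see \cite{Dav,HIMW} for closely related statements. Such decompositions were used for Lipschitz extension by Lee and Naor \cite{LN} and by Lang and Schlichenmaier \cite{LS}. In Section~\ref{sec:linear} a minimax argument produces one operator that works for all functions at once. This idea is borrowed from the theory of vertex sparsifiers \cite{CLLM,Eng,MM}, which corresponds to finite networks and $p=1$. Section~\ref{sec:W11} passes from $BV$ to $W^{1,1}$ by a blocking argument in the manner of Johnson and Zippin \cite{JZ}.

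The counterexample in Section~\ref{sec:counter} starts from a discrete cube with pendant edges, a configuration familiar from \cite{JLS,CLLM}. This yields an obstruction that involves only affine functions. To make all other functions extendable we average over many scales, as in the differentiation arguments of \cite{CK,LR}.

\section{Preliminaries}

In Sections~\ref{sec:retraction} and \ref{sec:linear}, $X$ is identified topologically with a subset of a closed connected surface $M$, and $C$ denotes constants that depend only on $M$. For planar $X$ we take $M$ to be the sphere. The average of $u$ over a set $B$ is denoted by $u_B$.

Every finite-dimensional normed space contains a finite set $\Sigma$ of unit vectors whose convex hull contains the ball of radius $1/2$. We call $\Sigma$ a \emph{net}. Then $\|P\|\le2\max_{u\in\Sigma}\|Pu\|$ for every linear operator $P$ on that space.

\subsection{Sobolev spaces}

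A Borel function $0\le g\in L^p(X)$ is a $p$-weak upper gradient of $u$ if, for $p$-almost every curve $\gamma$ parametrized by arc length, $u\circ\gamma$ is absolutely continuous and $|(u\circ\gamma)'|\le g\circ\gamma$ almost everywhere. We write q.e.\ for ``outside a set of zero $p$-capacity''.

The first two facts below are in \cite[Chapters 1 and 2]{BB}, the second being Proposition 2.3 there. The third is due to Eriksson-Bique and Poggi-Corradini \cite[Theorem 1.6]{EP}.

\begin{lem}\label{lem:newton}
Let $X$ be a metric measure space and $1\le p<\infty$.
\begin{enumerate}
\item Let $u,v\in N^{1,p}(X)$. Then $g_u=g_v$ a.e.\ on $\{u=v\}$. If $u\le v$ a.e., then $u\le v$ q.e.
\item Let $g_j$ be a $p$-weak upper gradient of $u_j\in N^{1,p}(X)$, and suppose that $u_j\to u$ and $g_j\to g$ in $L^p(X)$. Then $u$ has a representative in $N^{1,p}(X)$ with $g_u\le g$, and a subsequence of $(u_j)$ converges to it q.e.
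\item Continuous functions are dense in $N^{1,p}(X)$.
\end{enumerate}
\end{lem}

For $U=(u_1,\dots,u_N)\in N^{1,p}(X)^N$ we let $|U|$ be the pointwise $\ell_p^N$-norm, and we put $g_U=(\sum_i g_{u_i}^p)^{1/p}$. Thus
\[
\sum_i\|u_i\|_{N^{1,p}(X)}^p=\int_X|U|^p+g_U^p\,d\mu.
\]
If $\Psi$ is a $1$-Lipschitz function on $\ell_p^N$, then $g_U$ is a $p$-weak upper gradient of $\Psi\circ U$.

\subsection{Functions of bounded variation}

For $u\in L^1(X)$, let $\|u\|_{BV}$ be the infimum of $\liminf\|u_j\|_{N^{1,1}(X)}$ over all sequences $u_j\in N^{1,1}(X)$ that converge to $u$ in $L^1(X)$. This norm is lower semicontinuous in $L^1(X)$, and the functions of finite norm form the Banach space $BV(X)$. On an open set $\Omega\subset\rr^n$ the norm equals $\|u\|_{L^1(\Omega)}+|Du|(\Omega)$.

\begin{lem}\label{lem:BV}
The truncations $u^{(t)}=\max\{-t,\min\{u,t\}\}$ of $u\in BV(X)$ converge to $u$ in norm as $t\to\infty$. The $BV$-norm is weakly lower semicontinuous on $L^2(X)$.
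\end{lem}

\begin{proof}
The inequality $\|u^{(t)}\|+\|u-u^{(t)}\|\le\|u\|$ holds in $N^{1,1}(X)$ by Lemma~\ref{lem:newton}(1), and hence in $BV(X)$. Since $\liminf_{t\to\infty}\|u^{(t)}\|_{BV}\ge\|u\|_{BV}$, the first claim follows.

By convexity it suffices to prove the second claim for strong convergence. Let $u_j\to u$ in $L^2(X)$ with $\|u_j\|_{BV}\le1$. Then $u\in L^1(X)$. For $t>0$, the functions $u_j-u_j^{(t)}$ converge to $u-u^{(t)}$ in $L^2(X)$, and each of them vanishes outside a set of measure $1/t$. So they converge in $L^1(X)$, and $\|u-u^{(t)}\|_{BV}\le1$. Letting $t\to0$ gives $\|u\|_{BV}\le1$.
\end{proof}

\section{Pushing Sobolev maps into convex sets}\label{sec:retraction}

Let $t=7-2\chi(M)\ge3$. By Euler's formula, a graph embedded in $M$ has no $K_{3,t}$ minor. That is, it does not contain $3+t$ disjoint connected sets of vertices such that each of the first three is adjacent to each of the other $t$. This is the only global property of $M$ that we use.

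\subsection{A covering lemma}

\begin{lem}\label{lem:cover}
Let $V$ be the vertex set of a graph with no $K_{3,t}$ minor. Let $y$ be a map from $V$ to a normed space, with $|y(v)-y(w)|\le s$ for adjacent $v,w$. Call a set $A\subset V$ \emph{small} if it is connected and $\diam y(A)\le s$. Then there is a family of subsets of $V$ such that
\begin{enumerate}
\item every small set is contained in a member of the family;
\item every vertex belongs to at most four members;
\item $\diam y(H')\le20ts$ for every member $H'$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $V$ is connected. For each connected $H\subset V$ fix $o_H\in H$, and put $f_H(o_H)=0$. For other $v\in H$, let $f_H(v)$ be the least $n$ for which there are small sets $A_1,\dots,A_n\subset H$ with $o_H\in A_1$, $v\in A_n$ and $A_i\cap A_{i+1}\neq\emptyset$ for $i<n$.

Then $|y(v)-y(o_H)|\le sf_H(v)$, and $f_H$ oscillates by at most one on each small subset of $H$, in particular on each edge in $H$. If $f_H(v)=n\ge1$, the last set of a shortest chain is a small subset of $H$ that contains $v$ and on which $f_H$ takes exactly the values $n-1$ and $n$. Moving along a path in this set from $v$ to a vertex with $f_H=n-1$ will be called a \emph{step down in $H$}. By repeating such steps we see that the sets $\{f_H\le n\}$ are connected.

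A \emph{slab} of $H$ with index $k\ge0$ is a component of $\{v\in H: k\le f_H(v)\le k+1\}$. Every small subset of $H$ lies in a slab, and every vertex lies in at most two slabs. Our family consists of the slabs of the slabs of $V$. It satisfies (1) and (2).

Let $H$ be a slab of $V$ with index $k$, and let $H'$ be a slab of $H$ with index $l$. Suppose that $\diam y(H')>20ts$. Then $k,l\ge6$. Follow a path in $H'$ from a vertex $a_1$ to a vertex whose image is more than $20ts$ away from $y(a_1)$. On this path we find $a_2,\dots,a_t$ with $0\le|y(a_i)-y(a_1)|-20(i-1)s\le s$. Hence $|y(a_i)-y(a_j)|>18s$ for $i\ne j$. The three sets
\[
A=\{f_V\le k-1\},\qquad A'=\{v\in H: f_H(v)\le l-6\},\qquad H'
\]
are connected and disjoint.

At most seven steps down in $H$ lead from $a_i$ to $A'$. This route contains a path from $H'$ to $A'$ whose interior $\sigma_i$ avoids both sets. Some vertex $b_i\in\sigma_i$ satisfies $f_H(b_i)=l-3$.

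At most two steps down in $V$ lead from $b_i$ to $A$. Let $\alpha_i$ be the part of this route before its first vertex in $A$. Since $k\le f_V\le k+1$ on $\alpha_i$, we have $\alpha_i\subset H$. Moreover, $\alpha_i$ is a chain of at most two small subsets of $H$ starting from $b_i$. Hence $l-5\le f_H\le l-1$ on $\alpha_i$, and so $\alpha_i$ avoids $A'$ and $H'$.

Thus $B_i=\sigma_i\cup\alpha_i$ is connected, is disjoint from $A$, $A'$ and $H'$, and is adjacent to each of them. Since $y(B_i)$ lies within $9s$ of $y(a_i)$, the sets $B_1,\dots,B_t$ are disjoint. We have found a $K_{3,t}$ minor, a contradiction.
\end{proof}

\subsection{Partitions of unity}

\begin{lem}\label{lem:partition}
Let $U$ be a continuous map from $X\subset M$ to a normed space $Y$, and let $s>0$. There is a continuous partition of unity $(\phi_j)$ on $X$ such that
\begin{enumerate}
\item $\diam U(\{\phi_j>0\})\le Cs$ for each $j$;
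\item every point has a neighborhood in which all but at most four of the $\phi_j$ vanish, and in which each $\phi_j$ equals $\Phi_j\circ U$ for some $(C/s)$-Lipschitz function $\Phi_j\colon Y\to[0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the open sets $O\subset M$ with $\diam U(O\cap X)\le s/16$. Their union is an open subsurface containing $X$. Choose a locally finite triangulation of it in which every closed triangle lies in one such $O$.

Let $V$ be the set of triangles that meet $X$. Declare two of them adjacent if they share a side that meets $X$. This graph embeds in $M$. Choose $y(T)\in U(T\cap X)$ for each $T\in V$. Then $|y(T)-y(T')|\le s/8$ for adjacent triangles, and Lemma~\ref{lem:cover} applies. For $x\in X$, the set $V_x$ of triangles containing $x$ is connected in the graph, and $|y(T)-U(x)|\le s/16$ for $T\in V_x$.

For a member $H$ of the family from Lemma~\ref{lem:cover}, define
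\[
\rho_H(x)=\inf_\pi\max_{T\in\pi}|y(T)-U(x)|,\qquad
\psi_H(x)=\big(\min\{\rho_H(x),s/2\}-s/8\big)^+,
\]
where $\pi$ runs over the walks from $V_x$ to $V\setminus H$, and $\inf\emptyset=\infty$. If $\psi_H(x)>0$, then $V_x\subset H$. Hence $\diam U(\{\psi_H>0\})\le21ts$. The component of $\{T:|y(T)-U(x)|\le s/2\}$ that contains $V_x$ is small, so it lies in some $H$. For this $H$ we have $\psi_H(x)=3s/8$.

Fix $x_0\in X$ and $T_0\in V_{x_0}$. For $x$ near $x_0$ we have $V_x\subset V_{x_0}$, and $|y(T)-U(x)|\le s/8$ for all $T\in V_{x_0}$. Since $V_{x_0}$ is connected, $\psi_H(x)$ does not change if the walks are required to start from $T_0$ instead of $V_x$. Therefore, near $x_0$, we have $\psi_H=\Psi_H\circ U$ with a $1$-Lipschitz function $\Psi_H\ge0$, and $\psi_H=0$ unless $T_0\in H$.

The functions $\phi_H=\psi_H/\sum_{H'}\psi_{H'}$ have the required properties. Near $x_0$ one can take $\Phi_H=\Psi_H/\max\{3s/8,\sum_{H'\ni T_0}\Psi_{H'}\}$ if $T_0\in H$, and $\Phi_H=0$ otherwise.
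\end{proof}

\subsection{Convex constraints}

The point of the next proposition is that the constant depends on neither $N$ nor $K$.

\begin{prop}\label{prop:retract}
Let $1\le p<\infty$, let $K\subset\ell_p^N$ be closed and convex with $0\in K$, and let $U\in N^{1,p}(X)^N$. Then there is $W\in N^{1,p}(X)^N$ such that
\begin{equation}\label{eq:retract}
W\in K\quad\text{and}\quad|W-U|\le C\dist(U,K)\quad\text{q.e.},\qquad g_W\le Cg_U\quad\text{a.e.}
\end{equation}
In particular, $\sum_i\|w_i\|_{N^{1,p}(X)}^p\le C^p\sum_i\|u_i\|^p_{N^{1,p}(X)}$.
\end{prop}

\begin{proof}
The last claim follows from \eqref{eq:retract}, because $\dist(U,K)\le|U|$.

Assume first that $U$ is continuous, and put $\delta=\dist(U,K)$. Let $(\theta_k)_{k\in\zz}$ be a partition of unity on $(0,\infty)$ such that $\theta_k$ is $2^{1-k}$-Lipschitz and supported in $[2^{k-1},2^{k+1}]$. Let $(\phi_{k,j})_j$ be given by Lemma~\ref{lem:partition} with $s=2^k$. The functions $\eta_{k,j}=\theta_k(\delta)\phi_{k,j}$ form a locally finite partition of unity on $\{\delta>0\}$; we discard those that vanish identically.

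For each $(k,j)$ choose a point $x$ with $\eta_{k,j}(x)>0$, and a point $y_{k,j}\in K$ nearest to $U(x)$. By Lemma~\ref{lem:partition}(1),
\begin{equation}\label{eq:near}
|y_{k,j}-U|\le C\delta\quad\text{on }\{\eta_{k,j}>0\}.
\end{equation}
Define $W=\sum_{k,j}\eta_{k,j}y_{k,j}$ on $\{\delta>0\}$ and $W=U$ on $\{\delta=0\}$. Then $W\in K$ and $|W-U|\le C\delta$ everywhere, and $W$ is continuous.

Suppose that $\delta(x_0)>0$. In a small neighborhood of $x_0$,
\[
W=U(x_0)+\sum_{k,j}\eta_{k,j}\,\big(y_{k,j}-U(x_0)\big),
\]
and at most sixteen terms are not identically zero. In each of them, $\eta_{k,j}$ is a $C/\delta(x_0)$-Lipschitz function of $U$, and $|y_{k,j}-U(x_0)|\le C\delta(x_0)$ by \eqref{eq:near}. Hence, in this neighborhood, $w_i$ has a $p$-weak upper gradient of the form $\lambda_ig_U$, where the constants $\lambda_i$ satisfy $(\sum_i\lambda_i^p)^{1/p}\le C$.

Cover $\{\delta>0\}$ by a sequence of such neighborhoods. On $\{\delta>0\}$ define $h_i=\lambda_ig_U$, using at each point the first neighborhood that contains it. On $\{\delta=0\}$ put $h_i=g_{u_i}$. Along $p$-almost every curve, $w_i-u_i$ is continuous, vanishes on the closed set where $\delta=0$, and is locally absolutely continuous with an integrable derivative off this set. It is therefore absolutely continuous, and its derivative vanishes almost everywhere on that set. Thus $h_i$ is a $p$-weak upper gradient of $w_i$, and $g_W\le Cg_U$.

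For general $U$, choose continuous $U^n\to U$ in $N^{1,p}(X)^N$. After passing to a subsequence, $U^n\to U$ and $g_{U^n}\to g_U$ a.e., and these sequences are dominated by a function in $L^p(X)$. The corresponding $W^n$ and $g_{W^n}$ are then dominated as well. So the functions $w_i^n$ and $g_{w_i^n}$ have weakly convergent subsequences in $L^p(X)$, also when $p=1$. By Mazur's lemma, convex combinations of their tails converge in norm and a.e. By Lemma~\ref{lem:newton}(2) and convexity, the limit $W$ belongs to $N^{1,p}(X)^N$ and satisfies \eqref{eq:retract} a.e. The functions $\dist(W,K)$, $|W-U|$ and $\dist(U,K)$ belong to $N^{1,p}(X)$, so the first two conditions hold q.e.\ by Lemma~\ref{lem:newton}(1).
\end{proof}

\section{Linear extension from arbitrary sets}\label{sec:linear}

Fix $S\subset X$. Let $\mathcal B$ be either $N^{1,p}(X)$ with $1\le p<\infty$, or $BV(X)\cap L^\infty(X)$ with the $BV$-norm. In the second case we put $p=1$. A linear map $P$ from a subspace $F\subset\mathcal B$ to $\mathcal B$ is called \emph{admissible} if, for all $u\in F$ and $b\ge0$,
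\[
Pu=u\ \text{ on }S,\qquad\text{and}\qquad u\le b\ \text{ on }S\ \Longrightarrow\ Pu\le b\ \text{ on }X.
\]
Applying this to $\pm u$ with $b=0$, we see that $Pu$ depends only on $u|_S$. The admissible maps on $F$ form a convex set.

\subsection{Finite-dimensional subspaces}

\begin{lem}\label{lem:finite}
Every finite-dimensional subspace $F\subset\mathcal B$ has an admissible map of norm at most $C$.
\end{lem}

\begin{proof}
\noindent{\bf Step 1:} We show that for $u_1,\dots,u_N\in F$, not all zero, there is an admissible $P$ with
\begin{equation}\label{eq:average}
\sum_i\|Pu_i\|^p\le C_1^p\sum_i\|u_i\|^p,\qquad C_1=C_1(M).
\end{equation}
By adding small multiples of a basis to the list, we may assume that the $u_i$ span $F$. Put $U=(u_1,\dots,u_N)$. Let $K$ be the intersection of the sets $\{y\in\rr^N:\langle\alpha,y\rangle\le b\}$ over all $\alpha\in\rr^N$ and $b\ge0$ such that $\langle\alpha,U\rangle\le b$ on $S$. By the Lindel\"of property, countably many of these sets already have intersection $K$. Hence $U\in K$ on $S$.

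If $\mathcal B=N^{1,p}(X)$, let $W$ be given by Proposition~\ref{prop:retract}. Then $W\in K$ on $X$ and $W=U$ on $S$. Define
\[
P\langle\alpha,U\rangle=\langle\alpha,W\rangle,\qquad\alpha\in\rr^N.
\]
If $\langle\alpha,U\rangle=0$, then $\langle\alpha,\cdot\rangle$ vanishes on $K$, so $P$ is well defined. It is admissible by the definition of $K$, and it satisfies \eqref{eq:average}.

In the $BV$ case the set $K$ is bounded. Choose $u_i^n\in N^{1,1}(X)$ such that $u_i^n\to u_i$ in $L^1(X)$ and a.e., and $\|u_i^n\|_{N^{1,1}(X)}\to\|u_i\|_{BV}$. Apply Proposition~\ref{prop:retract} to $U^n$. The resulting maps $W^n$ are bounded in $L^1\cap L^\infty$, so a subsequence has a weak limit $W$ in $L^2$. By Mazur's lemma, $W\in K$ and $|W-U|\le C\dist(U,K)$ a.e. By Lemma~\ref{lem:BV}, $\sum_i\|w_i\|_{BV}\le C\sum_i\|u_i\|_{BV}$. Define $P$ as before.

\smallskip
\noindent{\bf Step 2:} Let $\Sigma$ be a net in $F$. Let $\mathcal C$ be the set of $\varphi\in\rr^\Sigma$ for which some admissible $P$ satisfies $\|Pu\|^p\le\varphi(u)$ for all $u\in\Sigma$. This set is convex and non-empty.

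Suppose that $\mathcal C$ does not meet the open convex set $\{\varphi:\max\varphi<2C_1^p\}$. A separating hyperplane then gives numbers $\lambda_u\ge0$ with sum one such that
\[
\sum_{u\in\Sigma}\lambda_u\|Pu\|^p\ge2C_1^p\quad\text{for every admissible }P.
\]
This contradicts Step 1 for the functions $\lambda_u^{1/p}u$. Hence some admissible $P$ has $\|Pu\|\le2C_1$ on $\Sigma$, and so $\|P\|\le4C_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $q=p$ if $\mathcal B=N^{1,p}(X)$ with $1<p<\infty$, and $q=2$ in the $BV$ case. Let $P_F$ and $C$ be given by Lemma~\ref{lem:finite}. For $u\in\mathcal B$, let $\mathcal K_u$ be the set of $v\in\mathcal B$ such that $\|v\|\le C\|u\|$, $v=u$ on $S$, and $\pm v\le b$ on $X$ whenever $b\ge0$ and $\pm u\le b$ on $S$.

The set $\mathcal K_u$ is convex and bounded in $L^q(X)$. It is also closed in $L^q(X)$. In the $BV$ case this follows from Lemma~\ref{lem:BV}. In the Sobolev case it follows from Lemma~\ref{lem:newton}(2), after applying reflexivity and Mazur's lemma to the upper gradients. Thus $\mathcal K_u$ is weakly compact in $L^q(X)$, and $P_Fu\in\mathcal K_u$ whenever $u\in F$.

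Choose an ultrafilter on the set of finite-dimensional subspaces of $\mathcal B$ that contains all the sets $\{F:u\in F\}$. Let $Pu$ be the weak limit of $P_Fu$ in $L^q(X)$ along it. Then $P$ is linear and $Pu\in\mathcal K_u$. So $P$ is admissible on $\mathcal B$, with norm at most $C$. In the $BV$ case, Lemma~\ref{lem:BV} shows that $Pu=\lim_{t\to\infty}Pu^{(t)}$ extends $P$ to all of $BV(X)$ with the same properties.

Finally set $E(u|_S)=Pu$. This is well defined, and $\|Ef\|\le C\|u\|$ for every extension $u$ of $f$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:networks}]
Realize the network as a metric graph whose edges have length $\epsilon$, and give the edge $e$ the measure $c_e\epsilon^{p-1}\,ds$. Points have positive capacity. The integral of $g_u^p$ is at least the energy of the values of $u$ at the vertices, with equality if $u$ is affine on each edge. The total measure is $\epsilon^p\sum_ec_e$. Theorem~\ref{thm:main} therefore gives linear extension operators $E_\epsilon$ with $\max|E_\epsilon f|\le\max|f|$ and
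\[
\ce(E_\epsilon f)\le C^p\Big(\ce(h)+\epsilon^p\max|h|^p\sum_ec_e\Big)
\]
for every extension $h$ of $f$. Let $\epsilon\to0$ along a sequence for which $E_\epsilon$ converges.
\end{proof}

\section{Linear extension for $W^{1,1}$}\label{sec:W11}

We prove Theorem~\ref{thm:domains}. For $p>1$ and for $BV$ it is the case $X=D$, $S=\Omega$ of Theorem~\ref{thm:main}. So let $p=1$. We may assume that $\Omega\ne\rr^2$. Unmarked norms in this section are those of $W^{1,1}(\Omega)$.

Every finite-dimensional subspace $F'\subset W^{1,1}(\Omega)$ has a linear extension operator of norm at most $C\Lambda$. Indeed, extend the elements of a net in $F'$ to functions of norm at most $\Lambda$, and apply Lemma~\ref{lem:finite} to the span of these extensions. It remains to split a general function into finite-dimensional pieces with summable norms.

\subsection{Whitney smoothing}

Take the Whitney squares $Q$ of $\Omega$ and the usual smooth partition of unity $\varphi_Q$, with $\varphi_Q$ supported in $\frac98Q$ \cite[Chapter VI]{Ste}. Touching squares have side ratio at most $4$, so $\varphi_Q=1$ on $\frac12Q$. Put
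\[
Au=\sum_Qu_{\frac12Q}\,\varphi_Q.
\]
The Poincar\'e inequality on the squares $\frac98Q$ shows that $\|Au\|\le C\|u\|_{BV(\Omega)}$. For $u\in W^{1,1}(\Omega)$ it also shows that the series $u-Au=\sum_Q\varphi_Q(u-u_{\frac12Q})$ converges absolutely in $W^{1,1}(\Omega)$. Hence $u-Au\in W_0^{1,1}(\Omega)$.

Let $\mathcal V$ be the space of functions in $W^{1,1}(\Omega)$ of the form $\sum_Qc_Q\varphi_Q$. Then $A$ is a projection onto $\mathcal V$. The restrictions of $\mathcal V$ to a set $\Omega'\Subset\Omega$ form a finite-dimensional space. Moreover, every bounded sequence in $\mathcal V$ has a subsequence that converges in $C^1_{\rm loc}(\Omega)$ to an element of $\mathcal V$.

\begin{lem}\label{lem:blocks}
There are linear operators $\Delta_k\colon\mathcal V\to\mathcal V$ of finite rank, $k\ge0$, such that $v=\sum_k\Delta_kv$ and $\sum_k\|\Delta_kv\|\le C\|v\|$ for all $v\in\mathcal V$.
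\end{lem}

\begin{proof}
Exhaust $\Omega$ by open sets $\Omega_j\Subset\Omega_{j+1}\Subset\Omega$, and put $X_j=\Omega\setminus\overline{\Omega_j}$. Let $E_j$ be the operator of Theorem~\ref{thm:main} for $BV(X_j)$ and the set $S_j=X_j\cap\Omega_{j+1}$. For $v\in\mathcal V$, define $P_jv=v$ on $\Omega_{j+1}$ and $P_jv=E_j(v|_{S_j})$ on $X_j$. The operator $R_j=AP_j$ depends only on $v|_{\Omega_{j+1}}$. Hence it has finite rank, and it is continuous with respect to convergence in $C^1_{\rm loc}(\Omega)$. Since $P_jv-v$ vanishes on $\Omega_{j+1}$,
\begin{equation}\label{eq:tail}
\|R_jv-v\|=\|A(P_jv-v)\|\le C_2\|v\|_{W^{1,1}(X_j)},
\end{equation}
where $C_2$ is absolute. In particular $R_jv\to v$.

We choose $j_1<j_2<\cdots$ inductively, starting from $j_1=1$ and $j_2=2$, and we put $\Delta_0=R_{j_1}$ and $\Delta_k=R_{j_{k+1}}-R_{j_k}$. Given $j_k$ and $j_{k+1}$, we claim that for some $j>j_{k+1}$,
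\begin{equation}\label{eq:block}
\|\Delta_kv\|\le2C_2\|v\|_{W^{1,1}(X_{j_k}\cap\Omega_j)}+2^{-k}\|v\|\quad\text{for all }v\in\mathcal V.
\end{equation}
Otherwise there are unit vectors $v_j$ that violate \eqref{eq:block}. A subsequence converges in $C^1_{\rm loc}(\Omega)$ to some $v\in\mathcal V$, and then $\|\Delta_kv\|\ge2C_2\|v\|_{W^{1,1}(X_{j_k})}+2^{-k}$. This contradicts \eqref{eq:tail}.

Take $j_{k+2}=j$. Each point belongs to at most two of the sets $X_{j_k}\cap\Omega_{j_{k+2}}$. Summing \eqref{eq:block} and using \eqref{eq:tail} for $\Delta_0$ proves the lemma.
\end{proof}

\subsection{Conclusion of the proof}

Let $L_k$ be a linear extension operator of norm at most $C\Lambda$ on the range of $\Delta_k$. Extend $u-Au$ by zero to $D$, and define
\[
Eu=(u-Au)+\sum_kL_k\Delta_kAu.
\]
By Lemma~\ref{lem:blocks} the series converges absolutely in $W^{1,1}(D)$, and $Eu=u$ on $\Omega$. Since $\Lambda\ge1$, the norm of $E$ is at most $C\Lambda$. \qed

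\section{Counterexamples in higher dimensions}\label{sec:counter}

Fix $1\le p<\infty$ with $p\ne2$. We first prove a version of Theorem~\ref{thm:counter} for networks.

\begin{prop}\label{prop:network}
For every $L\ge1$ there is a connected network with vertex set $V$, and a subset $V_0\subset V$, with the following properties. The edges with both ends in $V_0$ form a connected network on $V_0$. If $\ce_0$ is their energy and $\ce_1$ is the energy of the remaining edges, then
\begin{enumerate}
\item every $f\colon V_0\to\rr$ has an extension $h$ to $V$ with $\ce_1(h)\le C(p)\ce_0(f)$;
\item no linear extension operator $f\mapsto h$ satisfies $\ce_1(h)\le L\ce_0(f)$ for all $f$.
\end{enumerate}
\end{prop}

\subsection{Affine functions}

Let $\xi_1,\dots,\xi_d\in\rr^m$ and $\sigma,\tau>0$. For $y\in\{-1,1\}^d$ put $\xi(y)=\sum_iy_i\xi_i$, and let $y^i$ be $y$ with its $i$th sign reversed. We write $\EE$ for the average over $y$. For $g$ defined at the points $\xi(y)$ and for $h\colon\{-1,1\}^d\to\rr$, set
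\[
\cg(g,h)=\sigma^p\,\EE|g(\xi(y))-h(y)|^p+\tau^p\sum_{i=1}^d\EE\Big|\frac{h(y)-h(y^i)}2\Big|^p,
\qquad\Phi(g)=\min_h\cg(g,h).
\]
So $\cg$ is the energy of a discrete cube whose vertices are tied to the points $\xi(y)$. The function $\Phi^{1/p}$ is a seminorm that vanishes on constants. Write $\ell_a=\langle a,\cdot\rangle$, and let $|\cdot|_r$ be the $\ell_r$-norm.

\begin{lem}\label{lem:cube}
There is $C_0=C_0(p)$ with the following property. For every $L\ge1$ there are $m,d,\sigma,\tau$, vectors $\xi_i\in\zz^m$, a finite set $Z\subset\zz^m\setminus\{0\}$ containing the standard basis $e_1,\dots,e_m$, and weights $c_z>0$ such that, with $\|a\|^p=\sum_{z\in Z}c_z|\langle a,z\rangle|^p$,
\begin{enumerate}
\item $\Phi(\ell_a)\le C_0\|a\|^p$ for all $a\in\rr^m$;
\item no linear map $a\mapsto h_a$ satisfies $\cg(\ell_a,h_a)\le L^p\|a\|^p$ for all $a\in\rr^m$.
\end{enumerate}
\end{lem}

\begin{proof}
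Put $r=1+p/2$ if $p<2$, and $r=2$ if $p>2$. Using $r$-stable random variables, we can write $|a|_r^p=\int|\langle a,z\rangle|^p\,d\nu(z)$ for a finite measure $\nu$ on the unit sphere. Approximating $\nu$ by finitely many point masses in rational directions, we see that every positive multiple of $|a|_r$ is within a factor $2$ of a norm of the required form. Also, multiplying all the $\xi_i$ by an integer has the same effect as multiplying $a$ by it. So it suffices to prove (1) and (2) with rational $\xi_i$ and with $\|a\|=|a|_r$.

Let $Ta=(\langle a,\xi_i\rangle)_{i=1}^d$, so that $\ell_a(\xi(y))=\langle Ta,y\rangle$. If $Ta=b+b'$, then the choice $h(y)=\langle b',y\rangle$ and Khintchine's inequality give
\begin{equation}\label{eq:split}
\Phi(\ell_a)\le C(p)\,\sigma^p|b|_2^p+\tau^p|b'|_p^p.
\end{equation}
In the other direction, for any $h$ the vector $\hat h=(\EE[y_ih(y)])_{i=1}^d$ satisfies
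\begin{equation}\label{eq:hat}
\tau^p|\hat h|_p^p\le\cg(g,h).
\end{equation}

\noindent{\it Case 1: $p<2$.} Let $m=d$ and $\xi_i=e_i$. Choose $\lambda>0$ so that $\sigma:=\lambda^{r/2-1}=2L$, and put $\tau=\lambda^{r/p-1}$. Given $|a|_r=1$, let $b$ consist of the coordinates of $a$ of modulus at most $\lambda$, and let $b'=a-b$. Then $|b|_2^2\le\lambda^{2-r}$ and $|b'|_p^p\le\lambda^{p-r}$, so \eqref{eq:split} gives (1).

Suppose that a map as in (2) exists, and let $\beta_i$ be the $i$th coordinate of $\hat h_{e_i}$. Testing with $a=e_i$ gives $\sigma|1-\beta_i|\le L$, so $\beta_i\ge1/2$. By linearity, $\beta_i$ is the average of $a_i(\hat h_a)_i$ over $a\in\{-1,1\}^d$. Jensen's inequality and \eqref{eq:hat} now give $\tau^p2^{-p}d\le L^pd^{p/r}$. This is false for large $d$, since $p<r$.

\smallskip
\noindent{\it Case 2: $p>2$.} Let $\sigma=1$ and $\tau=2L$. Fix an integer $q>4L^2$, and then an integer $k$ so large that $\tau^pq(2/k)^{(p-2)/2}\le1$. Choose $q$ rational orthonormal bases of $\rr^2$ in which no two vectors are parallel. Their tensor powers of a sufficiently high order are $q$ orthonormal bases of $\rr^m$ whose $d=qm\ge k$ vectors $\xi_i$ satisfy $|\langle\xi_i,\xi_j\rangle|\le1/k$ for $i\ne j$.

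Given $|a|_2=1$, let $b$ consist of the $k$ coordinates of $Ta$ of largest modulus, and let $b'=Ta-b$. The Gram matrix of any $k$ of the $\xi_i$ has norm at most $2$. Hence $|b|_2^2\le2$ and $|b'|_\infty^2\le2/k$. Since $|Ta|_2^2=q$, we get $\tau|b'|_p\le1$, and \eqref{eq:split} gives (1).

Suppose that a map as in (2) exists, and put $Ba=Ta-\hat h_a$. Bessel's inequality gives $|Ba|_2\le L|a|_2$, and \eqref{eq:hat} gives $|\hat h_a|_p\le|a|_2/2$. Hence $(B\xi_i)_i\ge1/2$, so every row of the matrix $B$ has Euclidean length at least $1/2$. Computing the Hilbert--Schmidt norm of $B$ by rows and by columns, we obtain $qm/4\le mL^2$. This contradicts the choice of $q$.
\end{proof}

\subsection{Averaging over scales}

Keep the data of Lemma~\ref{lem:cube}. For an integer $R$, let $Q=\{0,\dots,R\}^m$ and
\[
\ce_0(f)=\sum_{z\in Z}c_z\sum_{x:\ x,\,x+z\in Q}|f(x+z)-f(x)|^p.
\]
The next lemma extends Lemma~\ref{lem:cube}(1) from affine functions to all functions.

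\begin{lem}\label{lem:scales}
There are positive integers $J$ and $K$ such that, for all $R$ and all $f\colon Q\to\rr$,
\[
\frac1J\sum_{j=1}^J2^{-jp}\sum_{x\in Q'}\Phi\big(f(x+2^j\,\cdot\,)\big)\le3C_0\,\ce_0(f),
\]
where $Q'=\{x\in Q:3K2^J\le x_i\le R-3K2^J\text{ for all }i\}$.
\end{lem}

\begin{proof}
Choose $K_0$ so that $B_0=\zz^m\cap[-K_0,K_0]^m$ contains $Z$ and all the points $\xi(y)$. Let $K\ge K_0$ and $B=\frac12\zz^m\cap[-2K,2K]^m$. For $g\colon B\to\rr$ put
\[
e(g)=\sum_{z\in Z}c_z|g(z)-g(0)|^p.
\]
By Lemma~\ref{lem:cube}(1), $\Phi(g)\le C_0e(g)$ for affine $g$. The \emph{defect} of a function at a triple $x-w,x,x+w$ is
\[
\frac{|\alpha|^p+|\beta|^p}2-\Big|\frac{\alpha+\beta}2\Big|^p\ge0,
\]
where $\alpha$ and $\beta$ are its two consecutive increments. Let $\Delta(g)$ be the sum of the defects of $g$ over all such triples in $B$.

For $z\in\zz^m$ and $r=1,2,4,\dots$, put
\[
N_r(z)=r^{-p}\sum_{x:\ x,\,x+rz\in Q}|f(x+rz)-f(x)|^p.
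\]
The defects of $f$ at all triples in $Q$ with $w=rz$ add up to at most $r^p(N_r(z)-N_{2r}(z))$. In particular $N_{2r}(z)\le N_r(z)$. Joining $x$ to $x+z$ by coordinate steps inside $Q$ shows that $N_1(z)\le C(z)\ce_0(f)$, where $C(z)$ does not depend on $R$.

For $j\ge1$ let $Q_j=\{x\in Q:x+2^jB\subset Q\}$, and write $g_{x,j}=f(x+2^j\,\cdot\,)$. By monotonicity of $N_r$ and by telescoping,
\begin{equation}\label{eq:telescope}
2^{-jp}\sum_{x\in Q_j}e(g_{x,j})\le\ce_0(f),\qquad
\sum_{j\ge1}2^{-jp}\sum_{x\in Q_j}\Delta(g_{x,j})\le C_K\ce_0(f).
\end{equation}
Here and below, $C_K$ may depend on $K$ and on the data of Lemma~\ref{lem:cube}, but not on $J$, $R$ or $f$. It suffices to find $K$ such that, for $1\le j\le J$,
\begin{equation}\label{eq:onescale}
2^{-jp}\sum_{x\in Q'}\Phi(g_{x,j})\le2C_0\ce_0(f)+C_K2^{-jp}\sum_{x\in Q_j}\Delta(g_{x,j}).
\end{equation}
Indeed, averaging over $j$ and using \eqref{eq:telescope} then proves the lemma for large $J$.

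\smallskip
\noindent{\it Case 1: $p>1$.} Take $K=K_0$. By strict convexity, $\Delta(g)=0$ only if all second differences of $g$ along lines vanish, that is, only if $g$ is affine. For non-constant affine $g$ we have $\Phi(g)<2C_0e(g)$. The functions $\Phi$, $e$ and $\Delta$ are continuous, $p$-homogeneous and unchanged by adding constants. By compactness, $\Phi\le2C_0e+C_K\Delta$ on $\rr^B$. Together with \eqref{eq:telescope}, this gives \eqref{eq:onescale}.

\smallskip
\noindent{\it Case 2: $p=1$.} Let $\Gamma=\zz^m\cap[-K,K]^m$. Denote by $\bar\Phi(g)$, $\bar e(g)$ and $\bar g$ the averages over $x\in\Gamma$ of $\Phi(g(x+\cdot))$, $e(g(x+\cdot))$ and $g(x+\cdot)|_{B_0}$, respectively.

The seminorms $\Phi$ and $e$ on $\rr^{B_0}$ satisfy $\Phi\le C_0e$ on affine functions. Hence $\Phi(\bar g)-C_0e(\bar g)$ is bounded by a constant, independent of $K$, times the sum of the absolute values of the pure and mixed second differences of $\bar g$ in coordinate directions. In each of these differences the average over $\Gamma$ telescopes to two faces of $\Gamma$. Therefore
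\begin{equation}\label{eq:smooth}
\Phi(\bar g)\le C_0\bar e(g)+\rho(g),
\end{equation}
where $\rho(g)$ is a fixed non-negative linear combination of terms $|g(x+e_i)-g(x)|$ whose coefficients add up to $O(1/K)$. Since $N_r(e_i)\le\ce_0(f)/c_{e_i}$, we can fix $K$ so large that
\begin{equation}\label{eq:rho}
2^{-j}\sum_{x\in Q_j}\rho(g_{x,j})\le C_0\ce_0(f).
\end{equation}

We claim that
\begin{equation}\label{eq:p1}
\bar\Phi(g)\le C_0\bar e(g)+\rho(g)+C_K\Delta(g).
\end{equation}
The right-hand side is a linear combination of terms $|g(x)-g(x')|$, so it equals the integral over $s\in\rr$ of its value at $\chi_{\{g>s\}}$. The left-hand side is a seminorm that vanishes on constants, so it is at most the corresponding integral. Hence we may assume that $g$ takes only the values $0$ and $1$. If $\Delta(g)>0$, then $\Delta(g)\ge1$, and \eqref{eq:p1} holds for large $C_K$.

Suppose that $\Delta(g)=0$. Then the functions $g(x+\cdot)|_{B_0}$, $x\in\Gamma$, are totally ordered. Otherwise there would be $x,x'\in\Gamma$ and $w,w'\in B_0$ with
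\[
g(x+w)=g(x'+w')=1,\qquad g(x'+w)=g(x+w')=0.
\]
These two pairs of points have the same midpoint, which lies in $B$, and either value of $g$ there produces a positive defect. It follows that the functions $g(x+\cdot)|_{B_0}$ are the characteristic functions of the level sets of $\bar g$, and
\[
\bar\Phi(g)=\int_0^1\Phi(\chi_{\{\bar g>s\}})\,ds\le\Phi(\bar g).
\]
The last inequality is obtained by using the level sets of a minimizer of $\cg(\bar g,\cdot)$ as competitors. Now \eqref{eq:smooth} proves \eqref{eq:p1}.

Finally, $Q'-2^j\Gamma\subset Q_j$, and so $\sum_{x\in Q'}\Phi(g_{x,j})\le\sum_{x\in Q_j}\bar\Phi(g_{x,j})$. The first estimate in \eqref{eq:telescope} also holds for $\bar e$. Thus \eqref{eq:rho} and \eqref{eq:p1} give \eqref{eq:onescale}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:network}]
Apply Lemma~\ref{lem:cube} with $2L$ in place of $L$, and then apply Lemma~\ref{lem:scales}. Choose $R$ so large that $\#Q'\ge\#Q/2$. Let $V_0=Q$, with the energy $\ce_0$ above. For each $x\in Q'$ and $1\le j\le J$, add a copy of $\{-1,1\}^d$. If $h$ equals $f$ on $Q$ and $h_{x,j}$ on these copies, set
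\[
\ce_1(h)=\frac1J\sum_{j=1}^J2^{-jp}\sum_{x\in Q'}\cg\big(f(x+2^j\,\cdot\,),h_{x,j}\big).
\]
Then (1) is Lemma~\ref{lem:scales}.

Suppose that a linear operator as in (2) exists, and apply it to $f=\ell_a$. Let $h_a$ be the average of $2^{-j}(h_{x,j}-\langle a,x\rangle)$ over $x$ and $j$. It depends linearly on $a$. By convexity,
\[
\cg(\ell_a,h_a)\le\frac{\ce_1(h)}{\#Q'}\le\frac{L\,\#Q\,\|a\|^p}{\#Q'}\le2L\|a\|^p.
\]
This contradicts Lemma~\ref{lem:cube}(2).
\end{proof}

\subsection{From networks to domains}

Fix $n\ge3$. In the rest of the paper, the constants implied by $\lesssim$ depend only on $n$ and $p$.

Take a network from Proposition~\ref{prop:network}. Place its vertices at points $x_v\in\rr^n$, no four of them coplanar, so that the edges become segments that meet only at common endpoints. Arrange that some $v_0\in V_0$ has strictly the smallest last coordinate. Choose balls $B_v=B(x_v,r_v)$ such that the closures of the balls $2B_v$ are disjoint and meet only the edges incident to their centers.

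For an edge $e=vw$, let $T_e$ be an open circular cylinder whose axis is the part of $[x_v,x_w]$ outside $\frac14B_v\cup\frac14B_w$. Denote its length by $l_e$, and choose the area $A_e$ of its cross-section so that
\[
A_el_e^{1-p}=\epsilon c_e.
\]
For small $\epsilon>0$ the cylinders are disjoint, and $T_e$ meets $2B_v$ only when $v$ is an end of $e$. We take the radii $r_v$, $v\ne v_0$, and then $\epsilon$, so small that $B_{v_0}$ has at least half of the total volume and all the other balls and the cylinders lie above the level $(x_{v_0})_n-r_{v_0}/2$.

Let $\Omega^0$ be the union of the balls $B_v$, $v\in V_0$, and the cylinders of the edges of $\ce_0$. Let $\Omega^1$ be the union of all the balls and the remaining cylinders. Then $\Omega^0\cap\Omega^1=\bigcup_{v\in V_0}B_v$.

For a function $h$ on the vertices, let $h^\sharp$ equal $h(v)$ on $B_v$. On $T_e$ let it be the continuous function of the axial coordinate that is constant within axial distance $r_v$ of $x_v$ and $r_w$ of $x_w$, and affine in between. For a Sobolev function $u$, put $\bar u(v)=u_{B_v}$. We claim that, for $i=0,1$,
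\begin{equation}\label{eq:transfer}
\int_{\Omega^i}|\nabla h^\sharp|^p\lesssim\epsilon\,\ce_i(h),\qquad
\epsilon\,\ce_i(\bar u)\lesssim\int_{\Omega^i}|\nabla u|^p.
\end{equation}

The first estimate holds because the affine part of $T_e$ has length at least $l_e/2$. For the second, let $T_{e,v}$ be the part of $T_e$ at axial distance less than $r_v/2$ from $x_v$. It lies in $B_v$ when $\epsilon$ is small, and its volume is $A_er_v/4$. Integration along lines parallel to the axis, H\"older's inequality and the bound $l_e\ge r_v$ give
\[
\epsilon c_e|u_{T_{e,v}}-u_{T_{e,w}}|^p\le\int_{T_e}|\nabla u|^p,\qquad
\epsilon c_e|u_{T_{e,v}}-u_{B_v}|^p\le4r_v^{-p}\int_{T_{e,v}}|u-u_{B_v}|^p.
\]
The sets $T_{e,v}$ are disjoint. Summing over the edges and using the Poincar\'e inequality on the balls proves \eqref{eq:transfer}.

Both $\Omega^0$ and $\Omega^0\cup\Omega^1$ are connected finite unions of bounded convex domains, so they support Poincar\'e inequalities. A dilation changes only the value of $\epsilon$ in \eqref{eq:transfer}. After shrinking the configuration we may therefore assume that, on each of these two domains,
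\begin{equation}\label{eq:poincare}
\|u-u_{B_{v_0}}\|_{L^p}\le\|\nabla u\|_{L^p}.
\end{equation}

Now let $u\in W^{1,p}(\Omega^0)$, and let $h$ be the extension of $\bar u$ given by Proposition~\ref{prop:network}(1). For $v\in V_0$, extend $u-u_{B_v}$ from $B_v$ to a function $\zeta_v$ supported in $2B_v$ with $\|\nabla\zeta_v\|_{L^p}\lesssim\|\nabla u\|_{L^p(B_v)}$. Define
\[
\tilde u=u\ \text{ on }\Omega^0,\qquad\tilde u=h^\sharp+\sum_{v\in V_0}\zeta_v\ \text{ on }\Omega^1.
\]
The two definitions agree on $\Omega^0\cap\Omega^1$. By \eqref{eq:transfer}, \eqref{eq:poincare} and the choice of volumes,
\begin{equation}\label{eq:piece}
\|\tilde u\|_{W^{1,p}(\Omega^0\cup\Omega^1)}\lesssim\|u\|_{W^{1,p}(\Omega^0)}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:counter}}

Carry out the construction for $L=k$, $k=1,2,\dots$, and call the resulting sets $\Omega_k^0$ and $\Omega_k^1$. Shrink them further and place them at bounded height above the cube $(0,1)^{n-1}\times(-1,0)$, in disjoint vertical columns over its top face. Join each ball $B_{v_0}$ to the cube by a thin open vertical cylinder that meets $\Omega_k^0\cup\Omega_k^1$ only within $B_{v_0}$. Let $\Omega$ be the union of the cube, these cylinders and the sets $\Omega_k^0$. Let $D=\Omega\cup\bigcup_k\Omega_k^1$. Both sets are bounded domains.

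Given $u\in W^{1,p}(\Omega)$, extend it to each $\Omega_k^1$ as above. The open sets $\Omega$ and $\Omega_k^1$ cover $D$, and the definitions agree on their overlaps. By \eqref{eq:piece}, the extension belongs to $W^{1,p}(D)$. Thus the restriction map is onto.

Suppose that $E$ is a bounded linear right inverse. For a function $f$ on the set $V_0$ of the $k$th network, let $u_f=(f-f(v_0))^\sharp$ on $\Omega_k^0$ and $u_f=0$ on the rest of $\Omega$. Since $u_f$ vanishes on $B_{v_0}$, it belongs to $W^{1,p}(\Omega)$. By \eqref{eq:transfer} and \eqref{eq:poincare}, $\|u_f\|_{W^{1,p}(\Omega)}^p\lesssim\epsilon\,\ce_0(f)$. The function
\[
h(v)=f(v_0)+(Eu_f)_{B_v},\qquad v\in V,
\]
extends $f$ and depends linearly on it. By \eqref{eq:transfer}, $\ce_1(h)\lesssim\|E\|^p\ce_0(f)$. For large $k$ this contradicts Proposition~\ref{prop:network}(2).

For $p=1$, the estimates \eqref{eq:transfer} and \eqref{eq:poincare} and the extensions from balls hold for $BV$-functions, with $|Du|$ in place of $|\nabla u|\,dx$. The same proof therefore applies to $BV$. \qed

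\end{document}
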